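\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{corr}[theo]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sR}{\mathsf R}
\newcommand{\sA}{\mathsf A}

\title{A two-loop Fried formula for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

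\begin{abstract}
Fried's formula recovers the Reidemeister torsion, the one-loop term of Chern--Simons theory, from the closed orbits of an Anosov flow. We show that the closed orbits also compute the two-loop term, once their linking numbers are taken into account.

We consider a real analytic transitive Anosov flow with orientable stable bundle on a rational homology $3$-sphere, and an acyclic character of order at least three. We insert the total self-linking number in the Dirichlet series of the inverse Ruelle zeta function. We prove that the new series continues meromorphically to the origin and is regular there. Its value is the one-loop term times the two-loop invariant of the character. The continuation rests on a cancellation between pairs of closed orbits and the single orbits obtained by reconnecting them.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed oriented manifold and $\rho$ a unitary representation of $\pi_1(M)$. If $H^\bullet(M,\rho)=0$, then $\rho$ is called acyclic, and it has a Reidemeister torsion $\tau_{\mathrm R}(\rho)>0$. Let $X$ be an Anosov vector field on $M$ with orientable stable bundle, and let $\mathcal P$ be its set of primitive closed orbits. The twisted Ruelle zeta function is
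$$
\zeta_{X,\rho}(s)=\prod_{\gamma\in\mathcal P}\det\bigl(1-\rho(\gamma)e^{-s\ell(\gamma)}\bigr),\qquad \Re s\gg1,
$$
where $\ell(\gamma)$ is the period. Fried \cite{Fr86} found that for geodesic flows of hyperbolic manifolds, the value of this function at $s=0$ gives the torsion. He asked how general the phenomenon is \cite{Fr87,Fr95}. In dimension three one has the following.

\begin{theo}[S\'anchez-Morgado \cite{SM}]\label{t:SM}
Assume that $\dim M=3$, that $X$ is real analytic and transitive, and that $\rho$ is acyclic. If neither $1$ nor $-1$ is an eigenvalue of $\rho(\gamma)$ for some $\gamma\in\mathcal P$, then $|\zeta_{X,\rho}(0)|^{-1}=\tau_{\mathrm R}(\rho)$.
\end{theo}

This was extended to smooth volume preserving flows by Dang--Guillarmou--Rivi\`ere--Shen \cite{DGRS} and to pseudo-Anosov flows by J\'ez\'equel--Zung \cite{JZ}. When $0$ is a resonance, $\zeta_{X,\rho}(0)$ must be replaced by the dynamical torsion of Chaubet--Dang \cite{CD}, which Bismut--Shen \cite{BS} constructed for all Anosov flows. Recent work treats generic representations \cite{HT} and shows that the uncorrected formula can fail in higher dimension \cite{BL}.

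In all these results, the topological invariant is the torsion. In dimension three, however, torsion is only the first term of a series, the perturbative expansion of Chern--Simons theory around a flat connection \cite{Wi}. The next term is the \emph{two-loop invariant}, an integral over pairs of points of $M$ \cite{AS,Ko,BC}. At the trivial connection it is essentially the Casson invariant \cite{KT}. Fried's formula can be read as the statement that the one-loop term may be computed in a gauge given by the flow \cite{HKS}. It is then natural to ask whether closed orbits compute the two-loop term as well.

We show that they do. From now on we make the following assumptions.
\begin{itemize}
\item[(H)] $M$ is a closed connected oriented $3$-manifold with $H_1(M,\mathbb Q)=0$. The vector field $X$ is real analytic, Anosov and transitive, and its stable bundle $E_s$ is orientable. The character $\rho:H_1(M,\mathbb Z)\to\mathbb C^*$ is acyclic, and $\rho^2\neq1$.
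\end{itemize}
Two distinct closed orbits have a linking number $\lk(\gamma,\gamma')\in\mathbb Q$. We define $\lk(\gamma,\gamma)$ by pushing $\gamma$ along the unstable bundle $E_u$. A \emph{multi-orbit} is a finite sum $\alpha=\sum m_\gamma\gamma$ with $m_\gamma\in\mathbb N$. We extend $\ell$ linearly, $\lk$ bilinearly and $\rho$ multiplicatively to multi-orbits. Expanding the Euler product gives
$$
\zeta_{X,\rho}(s)^{-1}=\sum_\alpha\rho(\alpha)e^{-s\ell(\alpha)}.
$$

\begin{theo}\label{t:main}
Assume \emph{(H)}. The series
$$
\sum_\alpha \lk(\alpha,\alpha)\,\rho(\alpha)\,e^{-s\ell(\alpha)},\qquad \Re s\gg1,
$$
continues meromorphically to a neighborhood of $\{\Re s>0\}\cup\{0\}$. It is holomorphic at $0$, where its value is
$$
\underbrace{\zeta_{X,\rho}(0)^{-1}}_{\text{one loop: torsion}}\ \times\ \underbrace{\Theta(M,\rho,\mathfrak f_X)}_{\text{two loops}}.
$$
Here $\mathfrak f_X$ is the homotopy class of the framing $\mathbb RX\oplus E_s\oplus E_u$, and $\Theta$ is the two-loop invariant of the framed manifold $(M,\mathfrak f_X)$ at $\rho$.
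\end{theo}

\section{Main results}

We first present the two objects that Theorem \ref{t:main} compares.

\subsection{The two-loop invariant}
Consider a reducible flat $\mathrm{SL}_2$-connection with adjoint local system $\rho\oplus\mathbf 1\oplus\rho^{-1}$. Its Feynman rules involve a chain contraction $K$ of the de Rham complex twisted by $\rho$, and a $2$-form $\omega$ on $M\times M$ which computes linking numbers. The two connected trivalent graphs with two loops give
$$
\int_{M\times M}\omega(x,y)\bigl(K(x,x)K(y,y)\pm K(x,y)K(y,x)\bigr).
$$
A framing $\mathfrak f$ is needed to make sense of this integral near the diagonal. The result is the number $\Theta(M,\rho,\mathfrak f)$ of Definition \ref{d:theta}. It is a version of the integrals of \cite{AS,Ko,BC}. The adjoint local system is not acyclic here, so we give the construction in full.

\subsection{The linking zeta function}
We write $\Lambda_{X,\rho}(s)$ for the series of Theorem \ref{t:main} multiplied by $\zeta_{X,\rho}(s)$. Put $w_\gamma=\rho(\gamma)e^{-s\ell(\gamma)}$ and $n_\gamma=w_\gamma/(1-w_\gamma)$. Summing over the multiplicities $m_\gamma$ gives
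\begin{equation}\label{e:Lambda}
\Lambda_{X,\rho}(s)=\sum_{\gamma,\gamma'\in\mathcal P}\lk(\gamma,\gamma')\,n_\gamma n_{\gamma'}+\sum_{\gamma\in\mathcal P}\lk(\gamma,\gamma)\,n_\gamma(1+n_\gamma).
\end{equation}
We call $\Lambda_{X,\rho}$ the \emph{linking zeta function}.

\subsection{Statement of the results}
Our first result is topological.

\begin{theo}\label{t:inv}
Let $M$ be an oriented rational homology $3$-sphere and $\rho$ an acyclic character. Then $\Theta(M,\rho,\mathfrak f)$ depends only on $M$, on $\rho$ and on the homotopy class of the framing $\mathfrak f$.
\end{theo}

The second is analytic.

\begin{theo}\label{t:cont}
Assume \emph{(H)}. There is $s_0>0$ such that $\Lambda_{X,\rho}$ continues meromorphically to $\{\Re s>0\}\cup\{|s|<s_0\}$. It is holomorphic at $0$, and $\Lambda_{X,\rho}(0)$ is the number $\sR(\mathbf 1)$ given by the finite formula \eqref{e:R}. In particular, $\Lambda_{X,\rho}(0)$ lies in the cyclotomic field generated by the values of $\rho$.
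\end{theo}

The third compares the two.

\begin{theo}\label{t:comp}
Assume \emph{(H)}. Then $\Lambda_{X,\rho}(0)=\Theta(M,\rho,\mathfrak f_X)$.
\end{theo}

Theorem \ref{t:main} follows from Theorems \ref{t:SM}, \ref{t:cont} and \ref{t:comp}. These results apply, for instance, to geodesic flows of analytic negatively curved metrics on orientable orbifolds of genus zero. Here is a family which includes infinitely many hyperbolic manifolds.

\begin{corr}\label{c:eight}
Let $|n|\geq3$ and let $M$ be the $n$-surgery on the figure-eight knot. Let $X$ be any analytic Anosov flow orbit equivalent to the Goodman--Fried flow on $M$ \cite{Go,Fr83}. Let $\rho$ send the meridian to an $n$-th root of unity $x\neq\pm1$, and put $u=x+x^{-1}-2$. Then
$$
\zeta_{X,\rho}(0)^{-1}=\frac{u}{u-1},\qquad \Lambda_{X,\rho}(0)=-\frac{u^2+7u+2}{n\,u\,(u-1)^2}.
$$
\end{corr}

\begin{rem}
We do not treat flows which are only smooth, nor characters with $\rho^2=1$. In particular, we do not obtain the Casson invariant. We also make no claim about the asymptotics of the Reshetikhin--Turaev invariants.
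\end{rem}

\subsection{Methods of proof}
In a symbolic model, $\lk(\gamma,\gamma')$ is the sum of a bilinear form and a count of crossings. The bilinear form contributes a second derivative of a dynamical determinant. The crossings are the difficulty, because the sign of a crossing depends on how two strands separate after following each other for an arbitrarily long time.

Reconnecting two orbits $A,B$ at a crossing gives a single orbit $AB$, with a self-crossing of the opposite sign. Thus the two sums in \eqref{e:Lambda} combine into a series
$$
\sum_{A,B}\pm\,\rho(A)\rho(B)\Bigl(e^{-s(\ell(A)+\ell(B))}-e^{-s\ell(AB)}\Bigr).
$$
Each term vanishes at $s=0$, but the series converges only for large $\Re s$. We fix the word $W$ along which the two strands follow each other, and we resum the rest with the resolvent of a transfer operator. The cancellation makes the remaining sum over $W$ converge for $\Re s>0$. At $s=0$ this sum is exactly critical, and it converges because $\rho(W)^2$ oscillates.

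To identify the value, we open the Anosov flow into a Smale flow. Near its recurrent set, the symbolic time is given by a closed $1$-form. We use the resolvent of this flow as the contraction $K$.

\subsection{Related works}
Formulas for two-loop invariants in terms of gradient flows are due to Fukaya \cite{Fu}, Watanabe \cite{Wa} and Lescop \cite{Le}. They involve finite sums or rational generating functions. Formula \eqref{e:R} resembles Lescop's formula for Heegaard diagrams. Zero modes in Chern--Simons theory are discussed by Cattaneo--Mn\"ev \cite{CM}.

The idea of weighting multi-orbits by $q^{\lk(\alpha,\alpha)}$ appears in Park's work on fibered knots \cite{Pa}, where orbits are counted by their degree. The series in Theorem \ref{t:main} is the derivative at $q=1$ of such a sum, with the true periods. The pairing of orbits by reconnection is familiar in quantum chaos since Sieber--Richter \cite{SR}.

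Averages of linking numbers of closed orbits were studied by Contreras \cite{Co} and Coles--Sharp \cite{CS}. Dang--Rivi\`ere \cite{DR} expressed linking numbers of Legendrian knots as values at zero of Poincar\'e series. Our transfer operators are a variant of those of Rugh \cite{Ru92,Ru96}.

\subsection{Plan of the paper}
In \S\ref{s:theta} we define $\Theta$ and prove Theorem \ref{t:inv}. In \S\ref{s:symb} we express linking numbers symbolically. In \S\ref{s:cont} we prove Theorem \ref{t:cont}. In \S\ref{s:comp} we prove Theorem \ref{t:comp} and Corollary \ref{c:eight}.

\section{The two-loop invariant}\label{s:theta}

Let $E$ be the flat line bundle with holonomy $\rho$, and let $d$ be the differential of $\Omega^\bullet(M,E)$. Brackets denote supercommutators. We represent a framing by a pair $(X,S)$ of pointwise independent vector fields, and we choose a metric for which they are orthonormal. In this section $X$ need not be Anosov.

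\subsection{Causal operators}
Let $\Delta\subset M\times M$ be the diagonal and $\sigma$ the exchange of the two factors. For small $r>0$, consider the closed cone
$$
\cC_X=\Delta\cup\bigl\{(x,\exp_xv):\ 0<|v|\leq r,\ \angle(v,-X(x))\leq r\bigr\}.
$$
Let $\cC_S$ be the union of the analogous cones for $\pm S$ and of their images under $\sigma$. The sets $\cC_X$, $\sigma\cC_X$ and $\cC_S$ meet pairwise only along $\Delta$.

An operator on $\Omega^\bullet(M,E)$ is \emph{causal} if it is continuous both on smooth forms and on currents, and its kernel is supported in $\cC_X$. Differential operators are causal. A product of causal operators is causal, with $r$ replaced by a multiple of $r$. Only products of a bounded number of factors will occur, so we ignore this change.

Let $\mathcal A$ be the space of sums of a causal operator and a smoothing operator. A smooth kernel supported in $\cC_X$ vanishes on $\Delta$. We may therefore define $\Str T$, for $T\in\mathcal A$, as the supertrace of the smoothing part of $T$. It vanishes on supercommutators.

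Average the pull-backs by the time-one maps of constant vector fields in the frame, against a smooth probability density concentrated near a small negative multiple of $X$. This gives a causal smoothing chain map $\Psi$. Cartan's formula gives a causal operator $h$ with $[d,h]=1-\Psi$, whose kernel is smooth away from $\Delta$.

A \emph{propagator} is an element $K\in\mathcal A$ of degree $-1$ with $[d,K]=1$. One example is $h+K_{\mathrm H}\Psi$, where $K_{\mathrm H}$ is the Hodge contraction of the acyclic complex $\Omega^\bullet(M,E)$.

Let $\mathcal W$ be the space of sums of a smooth form on $M\times M$ and a current supported in $\cC_S$. Construct $h$ as above, with $S$ in place of $X$ and with trivial coefficients, and antisymmetrize its kernel under $\sigma$. Since $M$ is a rational homology sphere, we can add a smooth form and obtain a $2$-form $\omega\in\mathcal W$ with
\begin{equation}\label{e:omega}
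\sigma^*\omega=-\omega,\qquad d\omega=\delta_\Delta-\mu\otimes1+1\otimes\mu .
\end{equation}
Here $\delta_\Delta$ is the Thom current of $\Delta$, and $\mu$ is any smooth $3$-form for which the right-hand side is exact. The form $\omega$ is smooth away from $\Delta$. We fix the sign of $\delta_\Delta$ so that $\int_{\gamma\times\gamma'}\omega=\lk(\gamma,\gamma')$ for disjoint closed curves.

\subsection{The two-point pairing}
For a smooth form $\omega$ and smoothing operators $T_1,T_2$, put
$$
I(\omega;T_1,T_2)=\Str\bigl((1+\sigma)\,\omega\,(T_1\otimes T_2)\bigr).
$$
The supertrace is taken on $\Omega^\bullet(M\times M,E\boxtimes E)$, where $\omega$ acts by multiplication and $\sigma$ by pull-back. For $\omega=a\otimes b$ this reads
\begin{equation}\label{e:I}
I(a\otimes b;T_1,T_2)=(-1)^{|b||T_1|}\bigl(\Str(aT_1)\Str(bT_2)+\Str(aT_1bT_2)\bigr).
\end{equation}
The \emph{direct term} pairs $\omega$ with $T_1(x,x)T_2(y,y)$. The \emph{exchange term} pairs it with $T_1(x,y)T_2(y,x)$.

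We extend $I$ trilinearly to $\mathcal W\times\mathcal A\times\mathcal A$ by three rules.
\begin{itemize}
\item If $\omega$ is supported in $\cC_S$ and both operators are smoothing, we keep both terms.
\item If $\omega$ is smooth, one operator is causal and the other is smoothing, we keep only the exchange term.
\item If two or three of the arguments are of the cone-supported type, the value is $0$.
\end{itemize}
The rules are consistent, because a smooth kernel supported in one of the three cones vanishes to infinite order on the other two. Formula \eqref{e:I} remains true for $T_1,T_2\in\mathcal A$.

\begin{lemm}\label{l:I}
For homogeneous arguments we have
\begin{gather}
I(d\omega;T_1,T_2)+(-1)^{|\omega|}I(\omega;[d,T_1],T_2)+(-1)^{|\omega|+|T_1|}I(\omega;T_1,[d,T_2])=0,\label{e:stokes}\\
I(\delta_\Delta;T_1,T_2)=0.\label{e:diag}
\end{gather}
If $\sigma^*\omega=-\omega$, then $I(\omega;T,1)=I(\omega;1,T)=0$, and $I(\omega;K,K')=I(\omega;K',K)$ for odd $K,K'$.
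\end{lemm}

\begin{proof}
The differential preserves each type of argument, so \eqref{e:stokes} is Stokes' formula, applied term by term. The map $\sigma$ reverses the normal orientation of $\Delta$, and it acts trivially on $E\boxtimes E|_\Delta$ since $E$ has rank one. Hence $(1+\sigma)\delta_\Delta=0$ as an operator, which gives \eqref{e:diag}. The number $I(\omega;T,1)$ involves only the restriction to $\Delta$ of the smooth part of $\omega$. This restriction vanishes if that part is antisymmetric. The last identity follows by conjugating by $\sigma$.
\end{proof}

\subsection{Definition and invariance}

\begin{defi}\label{d:theta}
For a propagator $K$ and a form $\omega$ as in \eqref{e:omega}, we set
$$
\Theta(M,\rho,\mathfrak f)=-I(\omega;K,K)+2\Str(\mu K^3).
$$
\end{defi}

The second term accounts for the cohomology of the trivial bundle. It vanishes when $K^2=0$.

\begin{proof}[Proof of Theorem \ref{t:inv}]
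Two propagators satisfy $K-K'=[d,K'K]$. It is thus enough to consider variations $\dot K=[d,\beta]$, with $\beta\in\mathcal A$ of degree $-2$. By Lemma \ref{l:I} and \eqref{e:I}, for any propagator $K'$,
\begin{equation}\label{e:var}
I(\omega;[d,\beta],K')=-I(d\omega;\beta,K')=\Str\bigl(\mu(\beta K'-K'\beta)\bigr).
\end{equation}
The operators $\beta K^2$, $K^2\beta$ and $K\beta K$ have degree $-4$, so they vanish. Their supercommutators with $d$ give
$$
\dot KK^2=K^2\dot K=0,\qquad K\dot KK=\beta K-K\beta.
$$
Hence the variations of the two terms of $\Theta$ cancel.

Next fix $\mu$. Two homotopies $h,h'$ used to construct $\omega$ differ by $[d,h'h]$ plus a smoothing operator, and $H^2(M\times M)=0$. So two choices of $\omega$ differ by $d\xi$, with $\xi\in\mathcal W$ antisymmetric. Lemma \ref{l:I} gives $I(d\xi;K,K)=0$.

If $\mu$ is replaced by $\mu+d\nu$, we may replace $\omega$ by $\omega-\nu\otimes1+1\otimes\nu$. Then $-I(\omega;K,K)$ increases by $2\Str(\nu K^2)$. Since $[d,K^3]=K^2$, we have $\Str(d\nu\,K^3)=-\Str(\nu K^2)$, and again $\Theta$ is unchanged.

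Finally, nearby framings and metrics admit common choices of $K$ and $\omega$, supported in narrower cones. So $\Theta$ is locally constant in these data.
\end{proof}

\section{A symbolic model for linking numbers}\label{s:symb}

We assume (H) in the rest of the paper.

\subsection{Opening the flow}
Every value of $\rho$ is taken on infinitely many closed orbits \cite{PP86}. Choose distinct orbits $\gamma_\pm\in\mathcal P$ with $\rho(\gamma_\pm)\neq1$. We apply Smale's DA construction to both, as in the proof of the template theorem of Birman--Williams \cite[Theorem 2.1]{BW}; see also \cite[\S2.2]{GHS}. It gives a smooth vector field $X'$, which is $C^0$-close to $X$ and has the following properties.
\begin{enumerate}
\item Its chain recurrent set $\cK$ consists of a repelling orbit $c_+$, an attracting orbit $c_-$, and a one-dimensional saddle basic set $\cK_0$.
\item The linearized Poincar\'e maps $P_\gamma$ of its closed orbits have positive eigenvalues, with eigenlines close to $E_s$ and $E_u$. We use these lines to define self-linking numbers.
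\item There is a continuous, boundedly finite-to-one surjection $\pi:\cK_0\to M$ which maps orbits of $X'$ onto orbits of $X$, locally injectively and preserving the direction. It is bijective on closed orbits, except that each of $\gamma_\pm$ has two preimages. We put $\pi(c_\pm)=\gamma_\pm$.
\item For closed orbits of $X'$ we have $\lk(\gamma,\gamma')=\lk(\pi\gamma,\pi\gamma')$ and $\rho(\gamma)=\rho(\pi\gamma)$.
\end{enumerate}

Let $\varepsilon_\gamma=-\sgn\det(1-P_\gamma)$. This is $1$ on $\cK_0$ and $-1$ on $c_\pm$. Given weights $w_\gamma$ on the primitive closed orbits of $X'$, put $n_\gamma=w_\gamma/(1-w_\gamma)$ and
\begin{equation}\label{e:Lw}
\Lambda[w]=\sum_{\gamma,\gamma'}\varepsilon_\gamma\varepsilon_{\gamma'}\lk(\gamma,\gamma')\,n_\gamma n_{\gamma'}+\sum_\gamma\varepsilon_\gamma\lk(\gamma,\gamma)\,n_\gamma(1+n_\gamma).
\end{equation}
The signs of the three orbits above $\gamma_\pm$ add up to $1$. Therefore
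\begin{equation}\label{e:same}
\Lambda_{X,\rho}(s)=\Lambda[w]\qquad\text{for}\quad w_\gamma=\rho(\gamma)e^{-s\ell(\pi\gamma)}.
\end{equation}

\subsection{The graph}
The set $\cK_0$ is a suspension of an irreducible subshift of finite type, and it is carried by a template \cite{BW}. Let $\cG$ be the graph whose vertices are the branch lines and whose edges are the strips. At each vertex, the outgoing edges are ordered along the branch line, and the incoming edges are ordered along the stable direction. By orientability, the points of a branch line are ordered lexicographically by their future itineraries. We write $\sgn(\cdot,\cdot)\in\{-1,0,1\}$ for comparison in these orders.

Inserting new branch lines replaces the length $|A|$ of paths by an arbitrary positive integer weighting of the edges. The group $H_1(\cG,\mathbb Z)$ has rank at least two, and $\rho^2$ is a nontrivial character of it, of some finite order $k$. Choose a weighting which defines a primitive class, and such that $\rho^2$ is not a multiple of this class modulo $k$. Then $\cG$ is aperiodic, and
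\begin{equation}\label{e:arith}
\text{there is no $a\in\mathbb R$ with $\rho(A)^2=e^{ia|A|}$ for all closed paths $A$.}
\end{equation}
Passing to a higher block presentation preserves these properties, and makes the rectangles of the Markov partition as small as we wish.

Choose roots of unity $\rho_e$, among the values of $\rho$, whose product along each closed path is its holonomy. Add two loops to the set of edges, one for each of $c_\pm$, and attach a variable $z_e$ to every edge. Let $m_e(\gamma)$ be the number of passages of $\gamma$ through $e$, and put
$$
\sZ[w](z)=\prod_\gamma\bigl(1-w_\gamma z^{m(\gamma)}\bigr)^{-\varepsilon_\gamma}.
$$
If $\sA(z)$ is the adjacency matrix of $\cG$ with weights $\rho_ez_e$, then
\begin{equation}\label{e:Zrho}
\sZ[\rho](z)=\frac{(1-\rho(c_+)z_+)(1-\rho(c_-)z_-)}{\det(1-\sA(z))}.
\end{equation}
The Conley index of $\cK_0$ is computed by the two-term complex $1-\sA(\mathbf 1)$ \cite{BF}. Those of $c_\pm$ are acyclic, and so is $M$. Hence
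\begin{equation}\label{e:acyclic}
\det(1-\sA(\mathbf 1))\neq0.
\end{equation}

\subsection{Crossings and reconnections}
For a closed path $A$ which runs $k$ times around $\gamma$, put $w(A)=w_\gamma^k$. Let $A^\infty$ be its infinite repetition. If $A$ and $B$ are closed paths with the same base vertex and last edges $a'$ and $b'$, put
$$
c(A,B)=\sgn(a',b')\,\sgn(A^\infty,B^\infty).
$$

\begin{lemm}\label{l:words}
Suppose that $A^\infty$ begins with $Wa$ and $B^\infty$ with $Wb$, where $a\neq b$ are edges. Then $(AB)^\infty$ begins with $Wa$ and $(BA)^\infty$ with $Wb$. In particular $|W|<|A|+|B|$.
\end{lemm}

\begin{proof}
Suppose that $(AB)^\infty$ and $(BA)^\infty$ both begin with a prefix $W'$ of $W$. Then $(AB)^\infty=A(BA)^\infty$ begins with $AW'$, which is a prefix of $A^\infty$ longer than $W'$. Likewise $(BA)^\infty$ begins with a prefix of $B^\infty$ longer than $W'$. The first claim follows by induction. The second holds because the two sequences have period $|A|+|B|$.
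\end{proof}

\begin{prop}\label{p:link}
There are rational numbers $b_{ee'}$ and a constant $\kappa=\pm\frac14$ with the following property. Put $D=\sum b_{ee'}(z_e\partial_{z_e})(z_{e'}\partial_{z_{e'}})$. If the weights $w_\gamma$ decay fast enough exponentially, then
\begin{equation}\label{e:split}
\Lambda[w]=\frac{D\,\sZ[w]}{\sZ[w]}(\mathbf 1)+\kappa N[w],\qquad N[w]=\sum_{A,B}c(A,B)\bigl(w(A)w(B)-w(AB)\bigr).
\end{equation}
The sum is over pairs of nonempty closed paths with the same base vertex.
\end{prop}

\begin{proof}
Embed a neighborhood of the template and of $c_\pm$ in $S^3$, preserving the orientation. This changes linking numbers by a bilinear form on the homology of the neighborhood. Choose a diagram in which the strips lie flat and cross each other as wholes. Such crossings also contribute a bilinear form in the numbers $m_e$.

At each branch line, let the incoming strips arrive side by side, in the order in which they are stacked. Two strands then cross there exactly when they come from different strips and their order on the branch line is opposite to that of the strips. All these crossings have the same sign. For a pair of strands from different strips, the number of crossings is $\frac12(1-c)$, and the constant $\frac12$ is again bilinear. Hence, also when $\gamma=\gamma'$,
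\begin{equation}\label{e:lk}
\lk(\gamma,\gamma')=\sum_{e,e'}b_{ee'}m_e(\gamma)m_{e'}(\gamma')+\kappa\sum_{A,B}c(A,B).
\end{equation}
Here $A$ and $B$ run over the choices of base points on $\gamma$ and $\gamma'$ at a common vertex. In particular, linking numbers are bounded by a multiple of the product of the lengths, and \eqref{e:Lw} converges.

Insert \eqref{e:lk} in \eqref{e:Lw}. The bilinear part gives $D\sZ/\sZ$, as one sees by differentiating $\log\sZ$ twice. In the first sum of \eqref{e:Lw}, the crossings give $\kappa\sum c(A,B)w(A)w(B)$.

In the second sum, write $n_\gamma(1+n_\gamma)=\sum_k k\,w_\gamma^k$. The factor $k$ counts the lifts of the second base point to the $k$-th iterate of $\gamma$. Cutting this iterate at the two base points writes it as $AB$. The two strands have futures $(AB)^\infty$ and $(BA)^\infty$, and they arrive by the last edges of $B$ and of $A$ respectively. By Lemma \ref{l:words}, their crossing sign is $c(AB,BA)=-c(A,B)$. So the second sum gives $-\kappa\sum c(A,B)w(AB)$.
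\end{proof}

We now define the rational function
\begin{equation}\label{e:R}
\sR(z)=\frac{D\,\sZ[\rho](z)}{\sZ[\rho](z)}.
\end{equation}
It is regular at $z=\mathbf 1$ by \eqref{e:Zrho} and \eqref{e:acyclic}. If the weights are multiplicative along paths, then $N[w]=0$. Thus
\begin{equation}\label{e:mult}
\Lambda[w]=\sR(z)\qquad\text{for}\quad w_\gamma=\rho(\gamma)z^{m(\gamma)}.
\end{equation}

\section{Meromorphic continuation}\label{s:cont}

In this section $w$ is the weight in \eqref{e:same}, and we write $N(s)=N[w]$. Constants are locally uniform in $s$, and $\theta$ denotes various numbers in $(0,1)$.

\subsection{Hyperbolic charts}
For each vertex, choose an analytic disc transverse to $X$ near the image under $\pi$ of the corresponding rectangle. Use rescaled coordinates $(x,y)$ whose axes are tangent to the stable and unstable directions at the center, in an adapted metric.

Since the rectangles are small, the transition maps have the form used by Rugh \cite{Ru92,Ru96}. Along an edge $e$, the flow of $X$ sends $(x,\sY_e(x,y'))$ to $(\sX_e(x,y'),y')$ in time $\tau_e(x,y')$. These three functions are holomorphic near the closed unit bidisc, and $(\sX_e,\sY_e)$ is a strict contraction into the open unit bidisc.

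For a path $W=e_1\cdots e_n$, the data $x_0=x$ and $y_n=y'$ determine a unique orbit $(x_k,y_k)_{0\le k\le n}$, by the contraction principle. We put $\sX_W=x_n$ and $\sY_W=y_0$, and we let $\tau_W(x,y')$ be the total time.

Let $\lambda_-(W)$ be the contraction rate of $E_s$ along $W$, and $\lambda_+(W)$ the inverse of the expansion rate of $E_u$. By bounded distortion, these numbers are defined and multiplicative up to bounded factors. For a closed path we take the exact multipliers. They are exponentially small in $|W|$. Both geometric potentials of an Anosov flow have zero pressure \cite{BR}, and $\pi$ is finite-to-one. Therefore
\begin{equation}\label{e:press}
\sum_{|W|=n}\lambda_\pm(W)\leq C.
\end{equation}
Write $W_{\le k}$ and $W_{>k}$ for the first $k$ edges of $W$ and the remaining ones, and put
$$
\eta(W)=\sum_{k=0}^{n}\lambda_-(W_{\leq k})\lambda_+(W_{>k}).
$$
Then $\eta(W)\geq\lambda_-(W)+\lambda_+(W)$, and \eqref{e:press} gives
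\begin{equation}\label{e:eta}
\sum_{|W|=n}\eta(W)\leq C(n+1).
\end{equation}

Hyperbolicity and bounded distortion give, on the bidisc,
$$
|\partial_x(x_k,y_k)|\leq C\lambda_-(W_{\leq k}),\qquad |\partial_{y'}(x_k,y_k)|\leq C\lambda_+(W_{>k}).
$$
The mixed derivatives of the orbit solve the linearized equations, with a source at step $k$ bounded by the product of these two quantities. The Green function of these equations decays exponentially. Summing over $k$, we get
\begin{equation}\label{e:tau}
|\partial_x\tau_W|+|\partial_{y'}\tau_W|\leq C,\qquad |\partial_x\partial_{y'}\tau_W|\leq C\eta(W).
\end{equation}

\subsection{Transfer operators}
Let $\mathcal H$ be the direct sum, over the vertices, of the spaces of $L^2$ differential forms on the torus $\{|x|=|y|=1\}$. We declare $1$-forms to be even, and $0$- and $2$-forms to be odd. For a nonempty path $W$, let $\cL_W$ be the operator between the corresponding summands with smooth kernel
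$$
\frac{\rho(W)e^{-s\tau_W(x,y')}}{(2\pi i)^2}\ d\log\bigl(y-\sY_W(x,y')\bigr)\wedge d\log\bigl(x'-\sX_W(x,y')\bigr).
$$
Here $\rho(W)$ is the product of the $\rho_e$. For the empty path at a vertex, $\cL_W$ is the projection on that summand.

The residue formula in the intermediate variables gives $\cL_W\cL_{W'}=\cL_{WW'}$. For a closed path $A$, the residue formula on the diagonal shows that the trace on $k$-forms is $w(A)\Tr\Lambda^kP_A/|\det(1-P_A)|$, where $P_A$ is the linearized return map of $X$. Hence
\begin{equation}\label{e:traces}
\Str\cL_A=w(A),\qquad \Tr\cL_A=w(A)\,\frac{(1+\lambda_-(A))(1+\lambda_+(A))}{(1-\lambda_-(A))(1-\lambda_+(A))}.
\end{equation}
Let $\varsigma$ be the graded flip of $\mathcal H\otimes\mathcal H$. Then
\begin{equation}\label{e:F}
w(A)w(B)-w(AB)=\Str\bigl((1-\varsigma)\,\cL_A\otimes\cL_B\bigr).
\end{equation}
Put $g(W)=|e^{-s\tau_W(0,0)}|$. By \eqref{e:tau}, the sup norm of the kernel of $\cL_W$ is comparable to $g(W)$. For closed paths it is also comparable to $|w(W)|$.

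\begin{lemm}\label{l:cancel}
Let $A,B$ be closed paths, and let $W$ be a common prefix of $A^\infty$ and $B^\infty$. Then
\begin{align}
\|(1-\varsigma)\cL_W\otimes\cL_W\|&\leq C\,g(W)^2\,\eta(W),\label{e:c1}\\
\|\cL_A\cL_W-w(A)\cL_W\|&\leq C\,|w(A)|\,g(W)\,\eta(W),\label{e:c2}\\
|w(A)w(B)-w(AB)|&\leq C\,|w(A)w(B)|\,\eta(W).\label{e:c3}
\end{align}
Estimate \eqref{e:c1} holds for every path $W$.
\end{lemm}

\begin{proof}
The case of the empty path is trivial. Otherwise we prove the estimates for the sup norms of the kernels.

Up to errors $O(\eta(W))$, we may replace $\sY_W(x,y')$ by $\sY_W(x,0)$ and $\sX_W(x,y')$ by $\sX_W(0,y')$. By \eqref{e:tau} we may also replace $\tau_W(x,y')$ by $\tau_W(x,0)+\tau_W(0,y')-\tau_W(0,0)$. By Cauchy's estimates the same holds for the differentials. After these replacements, the kernel is the product of a $1$-form in $(x,y)$ and a $1$-form in $(x',y')$. So it defines an operator $P$ of rank one with even range, and $(1-\varsigma)P\otimes P=0$. This proves \eqref{e:c1}.

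The path $AW$ begins and ends with $W$. Hence $\sY_{AW}-\sY_W=O(\lambda_+(W))$ and $\sX_{AW}-\sX_W=O(\lambda_-(W))$. Let $(x_1,y_1)$ be the position of the orbit along $AW$ at the end of $A$. Then
$$
(\tau_{AW}-\tau_W)(x,y')=\tau_A(x,y_1)+\tau_W(x_1,y')-\tau_W(x,y').
$$
We have $\partial_{y'}(x_1,y_1)=O(\lambda_+(W))$. By \eqref{e:tau}, the $y'$-derivative of the left-hand side is therefore $O(\eta(W))$. Writing $AW=WA'$ gives the same bound for the $x$-derivative. On the periodic orbit of $A$, the difference $\tau_{AW}-\tau_W$ equals the period. So it equals the period up to $O(\eta(W))$ everywhere, and \eqref{e:c2} follows.

By Lemma \ref{l:words}, $W$ is a prefix of $(AB)^\infty$. Apply \eqref{e:c2} to $AB$, and then successively to $B$ and $A$. This shows that $\cL_A\cL_B\cL_W$ is close both to $w(AB)\cL_W$ and to $w(A)w(B)\cL_W$, which gives \eqref{e:c3}.
\end{proof}

\subsection{Spectral bounds}
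Define the entire families of trace class operators
$$
\cL(s)=\sum_e\cL_e,\qquad \cM(s)=\frac{1-\varsigma}2\sum_e\cL_e\otimes\cL_e.
$$
The resolvent $R(s)=(1-\cL(s))^{-1}$ is meromorphic on $\mathbb C$.

\begin{lemm}\label{l:spec}
For $s$ near $0$, the operator $1-\cL(s)$ is invertible, and the trace norm of $\cM(s)^n$ is at most $C\theta^n$ for $n\geq1$.
\end{lemm}

\begin{proof}
By \eqref{e:arith}, neither $\rho$ nor $\rho^2$ is cohomologous to a constant on the subshift. The complex Ruelle--Perron--Frobenius theorem \cite[Chapters 4 and 5]{PP} and \eqref{e:press} then give
$$
\Bigl|\sum_{|A|=n}\rho(A)^j\lambda_\pm(A)\Bigr|\leq C\theta^n,\qquad j=1,2,
$$
where $A$ runs over closed paths. Moreover $\sum_{|A|=n}\lambda_\pm(A)^2\leq C\theta^n$.

By \eqref{e:traces}, $\Tr\cL(0)^n=\Tr\sA(\mathbf 1)^n+O(\theta^n)$. So $\det(1-t\cL(0))$ and $\det(1-t\sA(\mathbf 1))$ have the same zeros for $|t|<1/\theta$. By \eqref{e:acyclic}, the operator $1-\cL(0)$ is invertible. Next,
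\begin{align*}
\Tr\cM(0)^n&=\frac12\sum_{|A|=n}\bigl((\Tr\cL_A)^2-\Str\cL_A^2\bigr)\\
&=\sum_{|A|=n}\rho(A)^2\bigl(2\lambda_-(A)+2\lambda_+(A)\bigr)+O(\theta^n)=O(\theta^n).
\end{align*}
So $\cM(0)$ has spectral radius less than $1$. Both conclusions are stable under small changes of $s$.
\end{proof}

\subsection{The sum over overlaps}

\begin{prop}\label{p:N}
For some $s_0>0$, the function $N$ continues meromorphically to $\{\Re s>0\}\cup\{|s|<s_0\}$. It is holomorphic at $0$, and $N(0)=0$.
\end{prop}

\begin{proof}
If $c(A,B)\neq0$, then $A^\infty\neq B^\infty$. Let these sequences begin with $Wa$ and $Wb$, where $a\neq b$, and let $n=|W|$.

We call $A$ \emph{long} if $|A|\geq n+2$. In that case $A=WaUa'$, where $U$ is an arbitrary path. For fixed $W,a,a'$, the sum of the operators $\cL_A$ over $U$ is $\cL_W\cL_aR(s)\cL_{a'}$.

Otherwise we call $A$ \emph{short}, with \emph{defect} $n+1-|A|\geq0$. In that case $A$ is a prefix of $Wa$, and it is determined by $Wa$ and its defect. We use the same terminology for $B$.

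The sign $c(A,B)$ depends only on $a,b,a',b'$. We sum first over the free parts $U$ of the long paths. Up to sign, and up to exchanging $A$ and $B$, this leaves terms of three types:
\begin{gather*}
\Str\Bigl((1-\varsigma)(\cL_W\otimes\cL_W)\bigl(\cL_aR\cL_{a'}\otimes\cL_bR\cL_{b'}\bigr)\Bigr),\\
\Str\bigl((w(A)\cL_W-\cL_A\cL_W)\,\cL_bR\cL_{b'}\bigr),\qquad w(A)w(B)-w(AB).
\end{gather*}
They correspond to zero, one and two short paths. Each is meromorphic on $\mathbb C$. There are at most $C(n+1)^2$ of them for each $W$.

\smallskip
\emph{The half-plane $\Re s>0$.} Away from the poles of $R$, Lemma \ref{l:cancel} bounds each term by $Ce^{-cn\Re s}\eta(W)$ with $c>0$. For the third type we use $|A|+|B|>n$. By \eqref{e:eta}, the sum over $W$ converges normally after multiplication by $\det(1-\cL(s))^2$. This gives the continuation to $\Re s>0$.

\smallskip
\emph{A neighborhood of $0$.} Let $|s|<s_0$, with $s_0$ small enough for Lemma \ref{l:spec} to apply. Let $N_{n,j}(s)$ be the sum of the terms with $|W|=n$ in which the largest defect of a short path is $j$. We put $j=0$ if there is no short path. We prove two estimates.

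The first is
\begin{equation}\label{e:abs}
|N_{n,j}(s)|\leq C(n+1)^3e^{Cs_0n}\,\theta^j.
\end{equation}
Each term is at most $Ce^{Cs_0n}\eta(W)$, so for $j=0$ this follows from \eqref{e:eta}. If $A$ has defect $j\geq1$, then $W$ is determined by $A$: it is $A$ followed by $j-1$ further edges. These edges multiply each summand of $\eta(W)$ by a factor $O(\theta^j)$. Summing over $A$ with \eqref{e:press} gives \eqref{e:abs}.

The second is
\begin{equation}\label{e:osc}
|N_{n,j}(s)|\leq C^{j+1}\theta^{n}\qquad\text{if } n>2j.
\end{equation}
Write $W=W_1W_0W_2$ with $|W_1|=|W_2|=j$. A short path $A$ of defect $i\leq j$ occurs when the first $i$ edges of $Wa$ coincide with its last $i$ edges. This condition does not involve $W_0$. Moreover, $A$ is $W_1W_0$ followed by a nonempty prefix of $W_2a$. The requirement that $A$ and $B$ be closed is automatic in \eqref{e:F}, since the supertrace vanishes otherwise. So we may sum \eqref{e:F} freely over $W_0$. This writes $N_{n,j}$ as a sum of at most $C^{j+1}$ terms
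$$
\pm2\Str\bigl((\cL_{W_1}\otimes\cL_{W_1})\,\cM(s)^{n-2j}\,(T_1\otimes T_2)\bigr),\qquad \|T_i\|\leq C^{j+1}.
$$
Lemma \ref{l:spec} gives \eqref{e:osc}.

Choose $\epsilon>0$ with $C^\epsilon\theta<1$. Use \eqref{e:osc} for $j<\epsilon n$ and \eqref{e:abs} for $j\geq\epsilon n$. If $s_0$ is small enough, then $\sum N_{n,j}$ converges normally on $\{|s|<s_0\}$. It agrees with the previous continuation where $\Re s>0$.

\smallskip
\emph{The value at $0$.} Put $s=0$ and replace every $\cL_e$ by $t\cL_e$. Each $N_{n,j}$ becomes a meromorphic function of $t$, which is regular at $t=1$. For small $t$ it is given by a convergent series in which the weights $\rho(A)t^{|A|}$ are multiplicative, so it vanishes. Hence $N_{n,j}(0)=0$ for all $n$ and $j$.
\end{proof}

\subsection{Proof of Theorem \ref{t:cont}}
By \eqref{e:traces}, the function $\sZ[w](z)$ is the product of the two factors coming from $c_\pm$ and of the inverse superdeterminant of $1-\sum z_e\cL_e(s)$. It is thus meromorphic in $(s,z)$. By Lemma \ref{l:spec}, it is holomorphic and nonzero near $(0,\mathbf 1)$. At $s=0$ it equals $\sZ[\rho](z)$. So the first term of \eqref{e:split} is meromorphic on $\mathbb C$, with value $\sR(\mathbf 1)$ at $0$. We conclude by \eqref{e:same} and Proposition \ref{p:N}. \qed

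\section{Comparison with the two-loop invariant}\label{s:comp}

Let $S$ be a smooth vector field close to a nonvanishing section of $E_s$. The pair $(X',S)$ represents $\mathfrak f_X$, and we use it to compute $\Theta$. By Theorem \ref{t:cont}, we have to show that $\Theta=\sR(\mathbf 1)$.

\subsection{Local resolvents}
After a time change of $X'$, there is a $1$-form $\vartheta$ with $\vartheta(X')=1$ and the following property. On a neighborhood $\mathcal U$ of $\cK$, it is closed and has integer periods, and the period of a closed orbit is its word length. The length of $c_\pm$ is $1$. Put
$$
d_s=d+s\vartheta,\qquad L_s=[d_s,\iota_{X'}]=L_0+s.
$$
The connection $d_s$ is flat on $\mathcal U$. We take $\mu$ supported outside $\mathcal U$. For each of the three basic sets, choose a cutoff $\chi_i$ equal to $1$ near it and supported in a small isolating neighborhood inside $\mathcal U$.

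Dyatlov and Guillarmou \cite{DG1,DG2} proved that $\chi_iL_s^{-1}\chi_i$ continues meromorphically to $\mathbb C$, as an operator from smooth forms to currents. They also showed that its poles on $k$-forms are among the poles of
$$
\sum_{\gamma}\ell^{\#}(\gamma)\,\rho(\gamma)\,e^{-s\ell(\gamma)}\,\frac{\Tr\Lambda^k(P_\gamma\oplus1)}{|\det(1-P_\gamma)|}.
$$
Here $\gamma$ runs over all closed orbits of $X'$ in the basic set, with period $\ell$ and primitive period $\ell^\#$.

On $\cK_0$, the last factor equals $0$ or $1$, depending on $k$, up to an error bounded by a multiple of the sum of the contraction rate and the inverse expansion rate. Both geometric potentials have negative pressure, since $\cK_0$ is neither an attractor nor a repeller \cite{BR}. So the errors form a series which is holomorphic near $\{\Re s\geq0\}$. The main term is $0$ or the logarithmic derivative of $\det(1-e^{-s}\sA(\mathbf 1))$, which is regular at $0$ by \eqref{e:acyclic}. The same argument applies to $c_\pm$, because $\rho(c_\pm)\neq1$. Thus the three local resolvents are holomorphic at $s=0$.

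\subsection{A dynamical propagator}
Fix a small $t_0>0$, and let $\delta\ll t_0$. Let $\Psi_s$ be a smoothing operator obtained by averaging pull-backs by diffeomorphisms $\delta$-close to the identity, using the parallel transport of $d_s$. Let $h_s$ be the associated homotopy, so that $[d_s,h_s]=1-\Psi_s$ wherever $d_s$ is flat. Define
\begin{align*}
H_s&=\int_0^{t_0}\iota_{X'}e^{-tL_s}\,dt+h_se^{-t_0L_s}+\Psi_se^{-t_0L_s}h_s,\\
K_s&=H_s+\Psi_s\Bigl(\sum_i\chi_i\,\iota_{X'}e^{-t_0L_s}L_s^{-1}\chi_i\Bigr)\Psi_s .
\end{align*}
The operator $H_s$ is causal, and $[d_s,H_s]=1-\Psi_se^{-t_0L_s}\Psi_s$ wherever $d_s$ is flat. The second term of $K_s$ is smoothing and meromorphic in $s$. Hence
$$
F(s)=-I(\omega;K_s,K_s)
$$
is meromorphic on $\mathbb C$ and holomorphic at $0$.

We shall use the following \emph{localization principle}. Let $f$ be a Lyapunov function for $X'$, strictly decreasing along orbits outside $\cK$. All our kernels are supported $O(\delta)$-close to pairs of points joined by an orbit segment, and the segments have length at least $t_0$ for the smoothing kernels. A supertrace, or a term of $I$, involves closed chains made of boundedly many such segments, at least one of them of the second kind. Along a closed chain, $f$ varies only by $O(\delta)$. So, for small $\delta$, these chains lie in a small neighborhood of $\cK$. There $d_s$ is flat, $\sum\chi_i=1$ and $\mu=0$.

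\begin{lemm}\label{l:F0}
We have $F(0)=\Theta(M,\rho,\mathfrak f_X)$.
\end{lemm}

\begin{proof}
We have $[d,K_0]=1-Q$, where $Q$ is a smoothing chain map. Its kernel is supported near segments of length at least $t_0$ that have an endpoint in the closure of $\{\sum\chi_i\neq1\}$. Along such a segment, $f$ decreases by an amount bounded below independently of $\delta$. So $Q$ is nilpotent, and $K=K_0(1-Q)^{-1}$ is a propagator. By the localization principle, the terms containing $Q$ do not contribute to $I(\omega;K,K)$, and $\Str(\mu K^3)=0$.
\end{proof}

\subsection{Evaluation on closed orbits}

\begin{lemm}\label{l:Fs}
For $\Re s\gg1$ we have $F(s)=\Lambda[w]$, where $w_\gamma=\rho(\gamma)e^{-s|\gamma|}$.
\end{lemm}

\begin{proof}
For $\Re s\gg1$ we have $L_s^{-1}=\int_0^\infty e^{-tL_s}dt$. The closed chains lie in $\mathcal U$, so they depend on $s$ through $e^{-s\oint\vartheta}$. Hence $F(s)$ is a convergent power series in $e^{-s}$, and each coefficient involves bounded flow times only. We fix one coefficient. Only finitely many closed orbits are then relevant.

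Choose a smooth vector field $Y$ which, along these orbits, spans the eigenline close to $E_u$. Let $K_s'$ be the conjugate of $K_s$ by the time-$u$ map $\psi$ of $Y$, with $u$ small. By the localization principle, the computation \eqref{e:var} applies to these operators and to $d_s$, and its right-hand side vanishes. So $F(s)=-I(\omega;K_s,K_s')$, independently of the small parameters $\delta$ and $u$. We let $\delta\to0$, and then $u\to0$.

As $\delta\to0$, the kernels converge to the currents of integration on the graphs of the two flows. The closed orbits are nondegenerate, so all the intersections are transverse. The direct term is then carried by the tori $\gamma\times\psi(\gamma')$. The exchange term is carried by the surfaces
$$
\bigl\{(x,y):\ y=\varphi_t(x),\ \ x=\psi\varphi_{t'}\psi^{-1}(y),\ \ t,t'\geq0\bigr\},
$$
where $\varphi_t$ is the flow of $X'$ and $t+t'$ is close to $k$ times the period of some $\gamma$. As $u\to0$, such a surface converges to $\gamma\times\gamma$, covered $k$ times.

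We claim that, in a fixed neighborhood of $\Delta$, these surfaces avoid $\cC_S$, except at $t=0$ or $t'=0$. For $\gamma\times\psi(\gamma)$, the vector $y-x$ is close to the plane spanned by $X'$ and $Y$, and it does not vanish. For the exchange surface with $t$ or $t'$ small, $y-x$ is close to the direction of $\pm X'$. This part comes from the causal operators, so it is paired only with the smooth part of $\omega$.

It remains to consider $t$ and $t'$ close to $k_1$ and $k_2$ periods, with $k_1,k_2\geq1$. Let $\lambda\neq1$ be the eigenvalue of the Poincar\'e map on $Y$. Linearizing the equations shows that, modulo $X'$,
$$
y-x=u\,\frac{(\lambda^{k_1}-1)(1-\lambda^{k_2})}{1-\lambda^{k_1+k_2}}\,Y+O(u^2)
$$
when $t$ is exactly $k_1$ periods. This is nonzero and transverse to $S$. Changing $t$ slightly adds a vector close to the direction of $\pm X'$. The claim follows.

Thus the singular part of $\omega$ near $\Delta$ never contributes. In the limit we integrate $\omega$ over the tori $\gamma\times\gamma'$. This gives $\lk(\gamma,\gamma')$, also for $\gamma=\gamma'$, since $\gamma\times\psi(\gamma)$ avoids $\cC_S$ near $\Delta$.

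The multiplicities of these tori are the same as for a smooth form $\omega=a\otimes b$, with $a,b$ of degree one. They are given by Guillemin's trace formula \cite{Gu}. With $K=\iota_{X'}L_s^{-1}$, this formula reads
$$
\Str(aK)=\sum_\gamma\varepsilon_\gamma n_\gamma\int_\gamma a,\qquad \Str(aKbK)=\sum_\gamma\varepsilon_\gamma n_\gamma(1+n_\gamma)\int_\gamma a\int_\gamma b.
$$
By \eqref{e:I}, we obtain the corresponding coefficient of \eqref{e:Lw}.
\end{proof}

\subsection{Proof of Theorem \ref{t:comp}}
By Lemma \ref{l:Fs} and \eqref{e:mult}, we have $F(s)=\sR(e^{-s},\dots,e^{-s})$ for $\Re s\gg1$. Both sides are meromorphic, so the equality holds at $s=0$. By Lemma \ref{l:F0} and Theorem \ref{t:cont},
$$
\Theta(M,\rho,\mathfrak f_X)=F(0)=\sR(\mathbf 1)=\Lambda_{X,\rho}(0). \qed
$$

\subsection{Proof of Corollary \ref{c:eight}}
The closed orbits of $X$ correspond to the periodic orbits of $B^2$ on the torus, where $B=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. The fixed point corresponds to the core of the surgery, whose framed push-off is a meridian of the knot. We represent the core by this meridian. The period $\deg\gamma$ under $B^2$ is then the linking number of $\gamma$ with the knot. We have $\rho(\gamma)=x^{\deg\gamma}$ and$$
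Z(t):=\sum_\alpha t^{\deg\alpha}=\frac{(1-t)^2}{1-3t+t^2}.
$$
The character $\rho$ is acyclic, because $x\neq1$ and $x$ is not a root of the Alexander polynomial $1-3t+t^2$.

The surgery formula for linking numbers is
$$
\lk_M(\alpha,\alpha)=\lk_{S^3}(\alpha,\alpha)-\frac{(\deg\alpha)^2}{n}.
$$
The matrix $B$ induces an orientation-reversing symmetry of the knot exterior, which preserves the flow and the degree. So the terms $\lk_{S^3}$ cancel in each degree, and
$$
\sum_\alpha\lk_M(\alpha,\alpha)\,t^{\deg\alpha}=-\frac1n(t\partial_t)^2Z(t).
$$
Take for $\gamma_+$ the core of the surgery. The degree is then given by integer weights on the edges. By \eqref{e:mult}, the function $-(t\partial_t)^2Z/(nZ)$ is the restriction of $\sR$ to a monomial curve, which passes through $\mathbf 1$ at $t=x$. Likewise $Z(x)=\sZ[\rho](\mathbf 1)=\zeta_{X,\rho}(0)^{-1}$. With $u=t+t^{-1}-2$, we have
$$
Z=\frac u{u-1},\qquad (t\partial_t)^2Z=\frac{u^2+7u+2}{(u-1)^3}.
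$$
The corollary now follows from Theorem \ref{t:cont}. \qed

\begin{thebibliography}{DGRS}\small

\bibitem[AS]{AS} S. Axelrod and I. M. Singer, \emph{Chern--Simons perturbation theory II}, J. Differential Geom. 39 (1994).

\bibitem[BL]{BL} S. Becker and B. Lawton, \emph{Counterexamples to the ordinary Fried conjecture near hyperbolic metrics}, arXiv:2610.22281.

\bibitem[BW]{BW} J. Birman and R. F. Williams, \emph{Knotted periodic orbits in dynamical systems II: knot holders for fibered knots}, Contemp. Math. 20 (1983).

\bibitem[BS]{BS} J.-M. Bismut and S. Shen, \emph{Anosov vector fields and Fried sections}, arXiv:2405.14583.

\bibitem[BC]{BC} R. Bott and A. Cattaneo, \emph{Integral invariants of $3$-manifolds I, II}, J. Differential Geom. 48 (1998) and 53 (1999).

\bibitem[BF]{BF} R. Bowen and J. Franks, \emph{Homology for zero-dimensional nonwandering sets}, Ann. of Math. 106 (1977).

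\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[CM]{CM} A. Cattaneo and P. Mn\"ev, \emph{Remarks on Chern--Simons invariants}, Comm. Math. Phys. 293 (2010).

\bibitem[CD]{CD} Y. Chaubet and N. V. Dang, \emph{Dynamical torsion for contact Anosov flows}, Anal. PDE 17 (2024); arXiv:1911.09931.

\bibitem[CS]{CS} S. Coles and R. Sharp, \emph{Helicity, linking and the distribution of null-homologous periodic orbits for Anosov flows}, Nonlinearity 36 (2023).

\bibitem[Co]{Co} G. Contreras, \emph{Average linking numbers of closed orbits of hyperbolic flows}, J. London Math. Soc. 51 (1995).

\bibitem[DGRS]{DGRS} N. V. Dang, C. Guillarmou, G. Rivi\`ere and S. Shen, \emph{The Fried conjecture in small dimensions}, Invent. Math. 220 (2020).

\bibitem[DR]{DR} N. V. Dang and G. Rivi\`ere, \emph{Poincar\'e series and linking of Legendrian knots}, Duke Math. J. 173 (2024).

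\bibitem[DG1]{DG1} S. Dyatlov and C. Guillarmou, \emph{Pollicott--Ruelle resonances for open systems}, Ann. Henri Poincar\'e 17 (2016).

\bibitem[DG2]{DG2} S. Dyatlov and C. Guillarmou, \emph{Afterword: dynamical zeta functions for Axiom A flows}, Bull. Amer. Math. Soc. 55 (2018).

\bibitem[Fr83]{Fr83} D. Fried, \emph{Transitive Anosov flows and pseudo-Anosov maps}, Topology 22 (1983).

\bibitem[Fr86]{Fr86} D. Fried, \emph{Analytic torsion and closed geodesics on hyperbolic manifolds}, Invent. Math. 84 (1986).

\bibitem[Fr87]{Fr87} D. Fried, \emph{Lefschetz formulas for flows}, Contemp. Math. 58, Part III (1987).

\bibitem[Fr95]{Fr95} D. Fried, \emph{Meromorphic zeta functions for analytic flows}, Comm. Math. Phys. 174 (1995).

\bibitem[Fu]{Fu} K. Fukaya, \emph{Morse homotopy and Chern--Simons perturbation theory}, Comm. Math. Phys. 181 (1996).

\bibitem[GHS]{GHS} R. Ghrist, P. Holmes and M. Sullivan, \emph{Knots and links in three-dimensional flows}, Lecture Notes in Math. 1654, Springer, 1997.

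\bibitem[Go]{Go} S. Goodman, \emph{Dehn surgery on Anosov flows}, in Geometric dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Gu]{Gu} V. Guillemin, \emph{Lectures on spectral theory of elliptic operators}, Duke Math. J. 44 (1977).

\bibitem[HKS]{HKS} C. Hadfield, S. Kandel and M. Schiavina, \emph{Ruelle zeta function from field theory}, Ann. Henri Poincar\'e 21 (2020).

\bibitem[HT]{HT} T. Humbert and Z. Tao, \emph{Generic twisted Pollicott--Ruelle resonances and zeta function at zero}, arXiv:2602.12166.

\bibitem[JZ]{JZ} M. J\'ez\'equel and J. Zung, \emph{Zeta functions and the Fried conjecture for smooth pseudo-Anosov flows}, arXiv:2409.17014.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Feynman diagrams and low-dimensional topology}, First European Congress of Mathematics, Vol. II, Birkh\"auser, 1994.

\bibitem[KT]{KT} G. Kuperberg and D. Thurston, \emph{Perturbative $3$-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

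\bibitem[Le]{Le} C. Lescop, \emph{A formula for the $\Theta$-invariant from Heegaard diagrams}, Geom. Topol. 19 (2015).

\bibitem[Pa]{Pa} S. Park, \emph{Flow loops and quantum groups}, preprint.

\bibitem[PP86]{PP86} W. Parry and M. Pollicott, \emph{The Chebotarov theorem for Galois coverings of Axiom A flows}, Ergodic Theory Dynam. Systems 6 (1986).

\bibitem[PP90]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

\bibitem[Ru92]{Ru92} H. H. Rugh, \emph{The correlation spectrum for hyperbolic analytic maps}, Nonlinearity 5 (1992).

\bibitem[Ru96]{Ru96} H. H. Rugh, \emph{Generalized Fredholm determinants and Selberg zeta functions for Axiom A dynamical systems}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[SM]{SM} H. S\'anchez-Morgado, \emph{R-torsion and zeta functions for analytic Anosov flows on $3$-manifolds}, Trans. Amer. Math. Soc. 348 (1996).

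\bibitem[SR]{SR} M. Sieber and K. Richter, \emph{Correlations between periodic orbits and their r\^ole in spectral statistics}, Phys. Scripta T90 (2001).

\bibitem[Wa]{Wa} T. Watanabe, \emph{Morse theory and Lescop's equivariant propagator for $3$-manifolds with $b_1=1$ fibered over $S^1$}, preprint, 2014.

\bibitem[Wi]{Wi} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. 121 (1989).

\end{thebibliography}

\end{document}
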